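\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\cov}{\mathrm{Cov}}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Relevance of bond disorder for planar Potts loops}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the random-cluster model on the square lattice with independent and identically distributed edge parameters. The Harris criterion predicts that for cluster weight $2<q\le4$, any amount of such disorder changes the scaling limit. We prove this for the ensemble of loops: whatever the non-constant law of the parameters, the quenched law of the loops does not converge to the conformal loop ensemble of the homogeneous model. The discrepancy reaches a size that does not depend on the strength of the disorder. More generally, we show that a non-degenerate deterministic scaling limit of a disordered model has mixing exponent at least $1$.
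\end{abstract}

\section{Introduction}

The random-cluster model on $\ZZ^2$ is a random subgraph of the square lattice. An edge $e$ contributes a factor $p_e$ to the weight of a configuration if it is open and $1-p_e$ if it is closed, and each open cluster contributes a factor $q$. For integer $q$, this is the graphical representation of the $q$-state Potts ferromagnet; see \cite{Gr} for background. A configuration can be described by the loops that separate its open clusters from its dual clusters.

When $1\le q\le4$ and all the $p_e$ are equal to $\sqrt q/(1+\sqrt q)$, the large loops are described by the nested conformal loop ensemble $\CLE_\kappa$ of \cite{Sh,SW}, with
\[
\kappa=\kappa(q)=4\pi/\arccos(-\sqrt q/2).
\]
We refer to the recent preprints \cite{O1,ADHLM} for this convergence, which our proofs do not use.

Suppose now that the $p_e$ are first drawn independently from some law on $[0,1]$, and are then kept fixed. This is the random-bond model, and it includes the diluted one, where edges are removed at random. Can it have the same scaling limit as the homogeneous model?

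Harris \cite{Ha} proposed a criterion, which can be explained as follows. In the homogeneous model, the influence of one edge on an event of scale $n$ is about $n^{-\iota}$, where $\iota=3\kappa/8-1$ is the mixing exponent \cite{DM,LWZ,Pe}. There are about $n^2$ edges, and their parameters push in independent directions. The probability of the event should therefore fluctuate by about $\sigma n^{1-\iota}$, where $\sigma$ is the standard deviation of $p_e$. Disorder should be relevant when $\iota<1$, that is, when $q>2$. For the three-state Potts model, a new disordered fixed point has been studied by perturbative and numerical methods \cite{Lu,DPP,JLPSW}.

Several rigorous results point in this direction. Aizenman and Wehr \cite{AW} showed that disorder rounds first-order transitions in the plane, which concerns $q>4$. Chayes, Chayes, Fisher and Spencer \cite{CCFS} proved the bound $\nu\ge2/d$ for a finite-size correlation length of disordered systems. This bound is about the response to a change of parameter. To turn it into information on the critical scaling limit, one needs a scaling relation of the kind proved for homogeneous models by Kesten \cite{Ke} and by Duminil-Copin and Manolescu \cite{DM}. Av\'erous and Mahfouf \cite{AM} showed that crossing estimates survive a disorder whose strength vanishes fast enough with the size of the box. Finally, in the marginal case $q=2$, the preprint \cite{O2} shows that a weak two-valued disorder of fixed strength does not change the quenched limit of the interface. To our knowledge, it was not known for any $q\in(2,4]$ that the scaling limit has to change.

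Our results are the following.
\begin{itemize}
\item For $2<q\le4$ and every non-constant law of $p_e$, the quenched law of the loops does not converge in probability to $\CLE_{\kappa(q)}$, either in a simply connected domain or in the plane (Theorem~\ref{main}). As the law is arbitrary, this holds at every temperature.
\item There is a fixed neighborhood of $\CLE_{\kappa(q)}$ that the quenched law leaves, with probability bounded from below, at arbitrarily large scales. Neither the neighborhood nor the bound depends on the disorder.
\item For every $q>1$, if the quenched law converges in probability to a deterministic limit that has loops of both types around the origin, then the mixing exponent of this limit is at least $1$ (Theorem~\ref{general}). No conformal invariance is assumed.
\end{itemize}

The proof compares two bounds. The argument of \cite{CCFS} shows that the mean influence of an edge at scale $n$ is $O(1/(\sigma n))$. On the other hand, convergence to $\CLE_\kappa$ would imply that a change of boundary conditions is felt across an annulus of large fixed ratio $K$ with strength about $K^{-\iota}$. If such estimates can be multiplied along a sequence of annuli, we get a contradiction when $\iota<1$.

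This multiplication is the main difficulty. The disordered measure has no symmetry, and convergence gives crossing estimates only for macroscopic shapes and only in most environments. Proposition~\ref{gluing} is a version of the quasi-multiplicativity of \cite{DM} that needs no more than this. We borrow from \cite{DM} the idea of transmitting influence through the wiring of two boundary points. In place of their explorations, we use a coupling given by Strassen's theorem, which we then modify by resampling.

\section{Preliminaries}

\subsection{The model}

We fix $q>1$. We write $|z|$ for the supremum norm, and $\La_n$ both for $[-n,n]^2$ and for the set of edges that it contains. The random-cluster measure on a finite edge set $E$ with boundary condition $\xi$ is
\[
\phi^\xi_E(\om)\propto q^{k(\om^\xi)}\prod_{e\in E}p_e^{\om_e}(1-p_e)^{1-\om_e},
\]
where $k(\om^\xi)$ counts the clusters after the identifications of vertices prescribed by $\xi$. The superscripts $0$ and $1$ denote free and wired conditions. We use the following standard facts \cite{Gr}.
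\begin{enumerate}
\item Increasing functions are positively correlated (FKG).
\item Given the edges outside a set $S$, the law on $S$ is the random-cluster measure with the induced boundary condition.
\item If $\xi'$ makes more identifications than $\xi$, the density of $\phi_E^{\xi'}$ with respect to $\phi_E^\xi$ is increasing. In particular $\phi_E^{\xi'}$ dominates $\phi_E^\xi$.
\end{enumerate}
Let $T_S$ be the conditional expectation given the edges outside $S$. It maps increasing functions to increasing functions, and the FKG inequality for the conditional law gives
\begin{equation}\label{fkg}
\cov(f,g)\ge\cov(f,T_Sg)\qquad\text{for increasing $f$ and $g$.}
\end{equation}

A crossing of a closed rectangle is a continuous path in it that joins two opposite sides. It is open if it follows open edges, and dual if it follows duals of closed edges. A rectangle with integer corners has an open horizontal crossing if and only if it has no dual vertical crossing.

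If $f$ is an increasing function of the edges of $\La_r$, we put
\[
F(r)=\phi^1_{\La_r}(f)-\phi^0_{\La_r}(f).
\]
If $g$ is an increasing function of the edges of $\La_n\setminus\La_r$, we put
\[
G(r)=\phi^0_{\La_n}(g\mid\La_r\text{ open})-\phi^0_{\La_n}(g\mid\La_r\text{ closed}).
\]
The function $F$ is non-increasing and $G$ is non-decreasing. They bound the oscillation of the conditional mean of $f$ given edges outside $\La_r$, and of $g$ given edges of $\La_r$, respectively.

Let $\delta(r,n)$ be the maximum over $\xi$ of the total variation distance between the marginals of $\phi^\xi_{\La_n}$ and $\phi^0_{\La_n}$ on $\La_r$. The density of the first marginal with respect to the second is increasing. Considering the event that it exceeds $1$, we see that
\begin{equation}\label{start}
F(n)\ge\delta(r,n)\quad\text{for the indicator $f$ of some increasing event in $\La_r$.}
\end{equation}

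The parameters $(p_e)$ are i.i.d.\ under $\PP$, with values in $[0,1]$ and standard deviation $\sigma>0$. Conditioning on the states of edges is always understood through the induced boundary condition. Then $F$, $G$ and $\delta$ are continuous in the parameters, and $G(r)$ does not depend on those in $\La_r$. In proving deterministic inequalities, we may therefore assume that $0<p_e<1$.

\subsection{Loops}

The loops of a configuration are drawn through the midpoints of the edges. We keep only those that wind around the origin. Such a loop has type $+$ if its inner side is open and type $-$ if its inner side is dual. Types alternate along the nesting, and they are always part of the data.

We regard loops as closed curves in $\CC\setminus\{0\}$, with the uniform distance up to reparametrization. We consider collections $\Gamma$ of typed loops such that each compact annulus around the origin contains finitely many of them. The topology is generated by the maps $\Gamma\mapsto\sum_{\gamma\in\Gamma}u(\gamma)$, where $u$ is bounded, continuous, and supported on the loops contained in some compact annulus. Laws carry the weak topology. The usual convergence of loop ensembles, in which macroscopic loops of the same type are matched, implies convergence in this sense.

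For each $n$, let $\phi_n$ be a law on configurations of $\ZZ^2$, depending measurably on $(p_e)$, whose conditional law on $\La_n$ given the other edges is of the form $\phi^\xi_{\La_n}$. It can be a random-cluster measure in a domain containing $\La_n$, with any boundary condition, or an infinite-volume one. We denote by $Q_n$ the law under $\phi_n$ of the loops rescaled by $1/n$. This is the \emph{quenched law}; it is random under $\PP$.

A law $P$ on collections of loops is \emph{non-degenerate} if, for each type, there is with positive probability a loop of this type in $(-1/2,1/2)^2$. We also define
\[
\mu_P(\eps)=\sup_{A,B}|P(A\mid B)-P(A)|,\qquad
\iota(P)=\liminf_{\eps\to0}\frac{\log\mu_P(\eps)}{\log\eps}.
\]
Here $A$ is determined by the loops contained in $(-\eps,\eps)^2$, and $B$ is an event of positive probability determined by the loops that avoid $[-1,1]^2$. We call $\iota(P)$ the \emph{mixing exponent} of $P$.

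\subsection{The mean influence of an edge}

The following estimate is a form of the argument of \cite{CCFS}.

\begin{lemma}\label{upper}
Let $1\le t\le n$, and let $g$ be an increasing function with $|g|\le1$ that does not depend on the parameters. With covariances taken under $\phi=\phi^0_{\La_n}$,
\[
\sum_{e\in\La_t}\EE\,\cov(\om_e,g)\le4qt/\sigma.
\]
\end{lemma}

\noindent{\bf Proof.}
Put $X=\phi(g)$ and $I_e=\phi(g\mid\om_e=1)-\phi(g\mid\om_e=0)$. Then $0\le\cov(\om_e,g)\le I_e$, and
\[
X=\phi(g\mid\om_e=0)+I_e\,\frac{zp_e}{zp_e+1-p_e},
\]
where the first term, $I_e$ and $z\in[1/q,1]$ do not depend on $p_e$. The derivative of the fraction in $p_e$ is at least $1/q$. Conditioning on the other parameters, we get $\EE[X(p_e-\EE p_e)]\ge\sigma^2\EE[I_e]/q$. By Cauchy--Schwarz, the sum of the left-hand sides over $\La_t$ is at most $\sigma|\La_t|^{1/2}\le4\sigma t$.
\qed

\section{Circuits}

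In this section and the next one, the parameters are deterministic. We fix $\rho>0$ and a power of two $L\ge8$. Constants may depend on $q$, $\rho$ and $L$.

A pair $(x,m)$ is \emph{regular} if the two following events in $x+\La_{Lm}$ have probability greater than $\rho$: there is an open circuit around $x+\La_m$, under the free measure of this box; there is a dual circuit around $x+\La_m$, under its wired measure. This is an open condition on the parameters.

Let $s\ge N\ge64L$ be powers of two. The scale $s$ is \emph{$N$-regular} if $(x,m)$ is regular for all powers of two $m\in[s/N,s/(64L)]$ and all $x\in m\ZZ^2$ with $s/2\le|x|\le128s$. The number of these pairs is bounded in terms of $N$, and they involve only edges of $\La_{129s}\setminus\La_{s/4}$.

\begin{lemma}\label{rsw}
For $w\in(0,1]$ there are $N(w)$ and $c(w)>0$ with the following property. Let $s$ be $N(w)$-regular, and let $R\subset\{s\le|z|\le125s\}$ be an axis-parallel rectangle with both sides at least $ws$. Given any configuration outside the $ws/10$-neighborhood of $R$, each of the four crossing events of $R$ (open or dual, horizontal or vertical) has probability at least $c(w)$.
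\end{lemma}

\noindent{\bf Proof.}
Let $m$ be the largest power of two not exceeding $ws/(64L)$. Take consecutive points $x_i$ of $m\ZZ^2$ on a line within distance $m$ of the relevant midline of $R$, the first and last being just beyond the two sides to be joined. There are $O(L/w)$ of them. By FKG, with probability at least $\rho^{O(L/w)}$, each $x_i+\La_{Lm}$ contains a circuit of the required kind around $x_i+\La_m$.

The closed discs bounded by these circuits have a connected union. Keep those that are maximal for inclusion. If two of them meet, then so do their boundaries. The circuits that are kept thus form a connected set. It stays within $(L+1)m$ of the midline and reaches beyond both sides, so it contains the crossing.
\qed

\medbreak
We say that $s$ is \emph{regular} if it is $N(1)$-regular, and we put $\theta=c(1)^4$. For $u\in[0,t/2]$, let $R_1(u),\dots,R_4(u)$ be the rectangle
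\[
[-4t-u,4t+u]\times[2t+u,4t-u]
\]
and its images under quarter turns about the origin. Let $A_t(u)$ be the event that all four have an open crossing in the long direction, and $A^*_t(u)$ the same event for dual crossings. Each gives a circuit in $\La_{5t}$ around $\La_t$. We define the increasing functions
\[
g_{t,u}=1_{A_t(u)}-1_{A_t^*(u)},\qquad g_t=g_{t,0},
\]
and we write $G_t$ for the function $G$ associated with $g=g_t$ and $n=8t$.

\begin{lemma}\label{frames}
Let $s$ be regular, $t\in\{s,5s,25s\}$, $u\in[0,t/2]$, $n\ge5t$ and $\phi=\phi^0_{\La_n}$.
\begin{enumerate}
\item[(i)] If $f$ is an increasing function of $\La_t$, then $\cov_\phi(f,g_{t,u})\ge\theta F(5t)$.
\item[(ii)] If $g$ is an increasing function of $\La_n\setminus\La_{5t}$, and $\psi$ is $\phi$ conditioned on the states of some edges of $\La_t$, then $\cov_\psi(g,g_{t,u})\ge\theta G(t)$.
\item[(iii)] For every $\xi$, the density of the marginal of $\phi^\xi_{\La_{5t}}$ on $\La_t$ with respect to that of $\phi^0_{\La_{5t}}$ lies in $[\theta,1/\theta]$.
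\item[(iv)] For $r\le t$, we have $G_t(r)\ge\theta\,\delta(r,8t)$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.}
Write $A=A_t(u)$ and $A^*=A_t^*(u)$. By Lemma~\ref{rsw} and FKG, both have probability at least $\theta$ under all the measures considered.

Condition on the outermost open circuit in $\La_{5t}$ around $\La_t$ and on its exterior. The law inside is wired, and conditioning further on the increasing event $A$ can only increase the mean of $f$. The dual argument is the same. Hence, for every $\xi$,
\begin{equation}\label{circ}
\phi^\xi_{\La_n}(f\mid A)\ge\phi^1_{\La_{5t}}(f),\qquad
\phi^\xi_{\La_n}(f\mid A^*)\le\phi^0_{\La_{5t}}(f).
\end{equation}
Now
\[
\cov_\phi(f,g_{t,u})=\phi(A)\big[\phi(f\mid A)-\phi(f)\big]+\phi(A^*)\big[\phi(f)-\phi(f\mid A^*)\big],
\]
and both brackets are non-negative. This gives (i). With innermost circuits around $\La_t$, we get in the same way $\psi(g\mid A)\ge\phi(g\mid\La_t\text{ open})$ and $\psi(g\mid A^*)\le\phi(g\mid\La_t\text{ closed})$, and thus (ii).

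Let $O$ and $Z$ be the events that $\La_t$ is entirely open and entirely closed. The density in (iii) is increasing, so it is extremal on $O$ and $Z$. By \eqref{circ}, we have $\phi^0_{\La_{5t}}(O)\ge\theta\phi^1_{\La_{5t}}(O)$ and $\phi^\xi_{\La_{5t}}(Z)\ge\theta\phi^0_{\La_{5t}}(Z)$. This proves (iii).

For (iv), take $n=8t$, and let $O$ now be the event that $\La_r$ is open. By monotonicity of the density and by (i),
\[
\delta(r,8t)\le\frac{\phi^1_{\La_{8t}}(O)-\phi(O)}{\phi(O)}
\le\frac{\cov_\phi(1_O,g_t)}{\theta\,\phi(O)}
=\frac{\phi(g_t\mid O)-\phi(g_t)}{\theta}\le\frac{G_t(r)}{\theta}.
\]
\qed

\section{Gluing influences}

\subsection{Ordered pairs of configurations}

Let $\psi$ be a random-cluster measure, $h$ an increasing function and $\tau>0$. A \emph{witness} for $(h,\tau)$ is a finite measure $\pi$ on pairs $\om\le\om'$ such that both marginals of $\pi$ are at most $\psi$, configuration by configuration, and
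\begin{equation}\label{witness}
\cov_\psi(h,v)\ge\tau\int\big(v(\om')-v(\om)\big)\,d\pi
\qquad\text{for every increasing }v.
\end{equation}

Two operations preserve witnesses. The first is restriction to a set of pairs. The second is resampling on a set $S$: we replace the edges of $S$ in $\om$ and $\om'$ by samples of their respective conditional laws, coupled so that $\om\le\om'$. The marginals remain at most $\psi$, because $\psi$ is invariant under resampling. Inequality \eqref{witness} for the new measure follows from \eqref{fkg} and from \eqref{witness} applied to $T_Sv$.

\begin{lemma}\label{extend}
Let $\pi$ be a witness of mass $\lambda$ carried by $\{\om'\in H,\ \om\in V\}$. Suppose that $H$, $V$ and a third event $E$ are all increasing, or all decreasing, as functions of the edges of $S$, and that $T_S1_E\ge c$. Then there is a witness of mass at least $c\lambda^3/32$ carried by $\{\om'\in H,\ \om\in V\cap E\}$.
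\end{lemma}

\noindent{\bf Proof.}
We have $\psi(H\cap\{T_S1_H<\lambda/4\})\le\lambda/4$, and likewise for $V$. As the marginals are at most $\psi$, the pairs with $T_S1_H(\om')\ge\lambda/4$ and $T_S1_V(\om)\ge\lambda/4$ have mass at least $\lambda/2$. Resample these pairs on $S$, one edge at a time in a fixed order, with the same independent uniform variables for both configurations. Both new configurations are increasing functions of these variables. By the Harris inequality for product measures, the three events hold together with probability at least $c(\lambda/4)^2$.
\qed

\medbreak
A \emph{cross} is a pair of rectangles which, up to a translation and a quarter turn, has the form
\begin{equation}\label{cross}
R^o=[-\alpha-d,\alpha+d]\times[-\alpha',\alpha'],\qquad
R^*=[-\alpha,\alpha]\times[-\alpha'-d,\alpha'+d].
\end{equation}
In these coordinates, its events are $H=\{R^o$ has an open horizontal crossing$\}$ and $V=\{R^*$ has a dual vertical crossing$\}$. Note that $R_i(u)$ and $R_i(u+d)$ form a cross, in either order.

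\begin{lemma}\label{find}
Let $\beta\in(0,1]$, let $\eps\le\beta/128$ be a power of two, and suppose that $t$ and $d=\eps t$ are even integers. Assume that the conditional mean $\hat h$ of $h$ given the edges of $\La_{5t}\setminus\La_t$ has oscillation at most $\tau$, and that
\[
\cov_\psi(h,g_{t,u})\ge\beta\tau\qquad\text{for all }u\in[0,t/2].
\]
Then there are a cross formed by some $R_i(u)$ and $R_i(u+d)$, with $u\in d\ZZ$, and a witness for $(h,\tau)$ of mass at least $\beta\eps/8$ carried by $\{\om'\in H,\ \om\in V\}$.
\end{lemma}

\noindent{\bf Proof.}
Consider the signed measure $\nu=\tau^{-1}(\hat h-\psi(h))\,\psi$. Its positive and negative parts have the same mass and are at most $\psi$. By FKG, $\nu_+$ stochastically dominates $\nu_-$. Strassen's theorem \cite{St} gives a measure $\pi$ on pairs $\om\le\om'$ with marginals $\nu_-$ and $\nu_+$. The right-hand side of \eqref{witness} is then $\cov_\psi(\hat h,v)$. By \eqref{fkg}, $\pi$ is a witness, and there is equality in \eqref{witness} when $v$ depends only on $\La_{5t}\setminus\La_t$.

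For each $u$, consider the eight increasing events ``$R_i(u)$ has an open long crossing'' and ``$R_i(u)$ has no dual long crossing''. The sum of their indicators minus $g_{t,u}$ is still increasing. So the sum of their covariances with $h$ is at least $\beta\tau$. Integrate each indicator over $u\in[0,t/2]$. One of the eight resulting functions, say $Y$, satisfies
\[
\int\big(Y(\om')-Y(\om)\big)\,d\pi\ge\beta t/16.
\]
Since $0\le Y\le t/2$ and $\pi$ has mass at most $1$, the pairs with $Y(\om')-Y(\om)\ge\beta t/32$ have mass at least $\beta/16$.

The eight events are monotone in $u$, and $\beta t/32\ge4d$. For each such pair, there are thus consecutive multiples $u,u+d$ of $d$ at both of which the chosen event holds in $\om'$ and fails in $\om$. One of the at most $1/(2\eps)$ values of $u$ accounts for mass at least $\beta\eps/8$.

If the event is of the first kind, $\om'$ has an open long crossing of $R_i(u+d)$ and $\om$ has a dual short crossing of $R_i(u)$. If it is of the second kind, $\om'$ has an open short crossing of $R_i(u)$ and $\om$ has a dual long crossing of $R_i(u+d)$.
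\qed

\subsection{The gluing inequality}

\begin{prop}\label{gluing}
For every $M\ge1$ there are $N\ge N(1)$ and $c_*\in(0,1)$ with the following property. Let $s$ be $N$-regular, $n\ge256s$ and $\phi=\phi^0_{\La_n}$. Let $f$ and $g$ be increasing functions of $\La_s$ and of $\La_n\setminus\La_{128s}$ respectively, such that
\[
F(s)\le MF(128s)\qquad\text{and}\qquad G(128s)\le MG(s).
\]
Then $\cov_\phi(f,g)\ge c_*F(s)G(s)$.
\end{prop}

\noindent{\bf Proof.}
We may assume that $F(s)G(s)>0$, and, after doubling $M$, that $0<p_e<1$. Put $\beta=\theta/M$ and fix $\eps$ as in Lemma~\ref{find}. Below, $c_1,c_2,c_3$ are positive and depend only on $M,q,\rho,L$. We take $N$ large enough for the uses of Lemma~\ref{rsw}, and so that $\eps s$ is an even integer.

\medbreak
\emph{Step 1: a cross for $f$.}
By Lemma~\ref{frames}(i), Lemma~\ref{find} applies under $\phi$ with $h=f$, $t=s$ and $\tau=F(s)$. It gives a cross $(R_1^o,R_1^*)$ with events $H_1,V_1$. In the coordinates \eqref{cross}, define two more events:
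\begin{itemize}
\item $E_v$: the rectangle $[\alpha+d/2,\alpha+d]\times[-\alpha',\alpha']$ and its mirror image have open vertical crossings;
\item $E_h$: the rectangle $[\alpha+d/2,\alpha+2d]\times[-\alpha',\alpha']$ and its mirror image have open horizontal crossings.
\end{itemize}
The event $V_1$ does not depend on the edges within $d/20$ of these rectangles. By Lemmas~\ref{rsw} and \ref{extend}, there is a witness for $(f,F(s))$ of mass at least $2c_1$ carried by
\[
\{\om'\in H_1,\ \om\in E_v\cap B\},\qquad\text{where }B=E_h\cap V_1.
\]
All these events depend only on $\La_{5s}$. Let $S_0$ be the set of edges contained in $R_1^o$. The pairs for which $\phi(B\mid\om_{S_0})<c_1$ have mass at most $c_1$. We discard them, and call the remaining witness $\pi_1$.

Put $\hat g(\om)=\phi(g\mid\om_{S_0})$. By \eqref{fkg} and \eqref{witness},
\begin{equation}\label{step1}
\cov_\phi(f,g)\ge F(s)\int\big(\hat g(\om')-\hat g(\om)\big)\,d\pi_1.
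\end{equation}

Fix a pair in the support of $\pi_1$ and let $\psi=\phi(\,\cdot\mid\om_{S_0})$. Choose vertices $x$ and $y$ on the two vertical crossings given by $E_v$, and let $\mathcal C$ be the event that $x$ and $y$ are connected. Since $\om'\in H_1\cap E_v$, they are connected in $\om'$ by edges of $S_0$. The boundary condition induced by $\om'_{S_0}$ thus makes all the identifications induced by $\om_{S_0}$, and also identifies the clusters of $x$ and $y$. This last identification multiplies the weights of $\psi$ by a constant times $1+(q-1)1_{\mathcal C}$. Therefore
\begin{equation}\label{boost}
\hat g(\om')-\hat g(\om)\ge\frac{(q-1)\cov_\psi(g,1_{\mathcal C})}{1+(q-1)\psi(\mathcal C)}
\ge\frac{q-1}{q}\,\cov_\psi(g,1_{\mathcal C}).
\end{equation}
It remains to bound this covariance from below by a constant times $G(s)$. From now on, all configurations agree on $S_0$ with the one that defines $\psi$, and $(\om,\om')$ denotes a new pair.

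\medbreak
\emph{Step 2: a cross for $g$.}
By Lemma~\ref{frames}(ii), Lemma~\ref{find} applies under $\psi$ with $h=g$, $t=25s$ and $\tau=G(128s)$. It gives a cross $(R_2^o,R_2^*)$ in $\{50s\le|z|\le113s\}$, with events $H_2,V_2$.

By Lemma~\ref{frames}(iii) with $t=5s$, conditioning $\phi$ on the edges outside $\La_{25s}$ changes probabilities in $\La_{5s}$ by a factor in $[\theta^2,\theta^{-2}]$. Under $\psi$, the conditional probability of $B$ given these edges is thus at least $\theta^4\psi(B)\ge\theta^4c_1$. Resampling on $\La_{25s}\setminus S_0$ does not affect $H_2$ or $V_2$. It produces a witness for $(g,G(128s))$ of mass at least $c_2$ carried by
\[
\{\om'\in H_2,\ \om\in V_2\cap B\}.
\]

\medbreak
\emph{Step 3: joining the crosses.}
We give each cross four \emph{ends}, described in its own coordinates \eqref{cross}. The dual ends are $[-\alpha,\alpha]\times[\alpha'+d/2,\alpha'+d]$ and its mirror image. The open ends are $I\times[-\alpha',\alpha']$ and its mirror image, where $I=[\alpha+3d/2,\alpha+2d]$ for the first cross and $I=[\alpha+d/2,\alpha+d]$ for the second one. A vertical crossing of an open end meets the corresponding path of $E_h$ or $H_2$. A horizontal crossing of a dual end meets the path of $V_1$ or $V_2$.

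The bounding rectangles of the two crosses with their ends are disjoint, and they lie in the annulus $\{s<|z|<125s\}$. On the boundary of each, open and dual ends alternate. We can therefore join the four ends of the first cross to ends of the same kind of the second one by four disjoint axis-parallel polygonal lines, which lie in the annulus and outside both bounding rectangles. (Take four parallel strands along an arc from one rectangle to the other, and turn them around the second rectangle until the kinds agree.)

Cover each line by a chain of thin rectangles, each crossing the next, the first and last passing through the two ends. Let $E^o$ be the event that the rectangles of the two open chains are crossed lengthwise, and the four open ends vertically, by open paths. Define $E^*$ in the same way with the dual chains, horizontal crossings of the dual ends, and dual paths.

After scaling by $s$, there are only finitely many possible pairs of crosses. We can thus use a bounded number of rectangles, all of sides at least $ws$ with $w=w(\eps)$, in such a way that the $ws/10$-neighborhoods $S^o$ and $S^*$ of the two families have the following properties:
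\begin{itemize}
\item $S^o$, $S^*$ and $S_0$ are disjoint;
\item $V_1$ and $V_2$ do not depend on $S^o$;
\item $E_h$ and $H_2$ do not depend on $S^*$.
\end{itemize}
The events $H_2$, $V_2\cap B$ and $E^o$ are then increasing in the edges of $S^o$. The events $H_2$, $V_2\cap B\cap E^o$ and $E^*$ are decreasing in the edges of $S^*$. By Lemma~\ref{rsw}, FKG and two applications of Lemma~\ref{extend}, we obtain a witness of mass at least $c_3$ carried by
\[
\{\om'\in H_2,\ \om\in V_2\cap B\cap E^o\cap E^*\}.
\]

For such a pair, $x$ and $y$ are joined in $\om$ to the vertical crossings of the two open ends of the second cross. These are joined in $\om'\ge\om$ by the path of $H_2$. Hence $\om'\in\mathcal C$.

On the other hand, $V_1$, $V_2$ and $E^*$ give a closed dual curve in $\om$. It consists of a path in $R_1^*$ from below $R_1^o$ to above $R_1^o$, and of a path that avoids $R_1^o$. The segment $[x,y]$ lies in $R_1^o$ and cuts $R_1^*$ in two, so its intersection number with the curve is odd. The curve thus separates $x$ from $y$, and $\om\notin\mathcal C$.

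Applying \eqref{witness} with $v=1_{\mathcal C}$ gives $\cov_\psi(g,1_{\mathcal C})\ge c_3G(128s)\ge c_3G(s)$. With \eqref{step1} and \eqref{boost}, the proposition follows with $c_*=c_1c_3(q-1)/q$.
\qed

\section{Instability of slowly mixing limits}

We now return to random parameters.

\begin{theorem}\label{general}
Let $q>1$, let $P$ be a non-degenerate law with $\iota(P)<1$, and let $b>1/(1-\iota(P))$. There are a neighborhood $\mathcal U$ of $P$ and constants $\eta>0$ and $C$, depending only on $q$, $P$ and $b$, such that the following holds. For every law of the parameters with $\sigma>0$, every choice of $(\phi_n)$ and every $r\ge1$,
\[
\PP(Q_n\notin\mathcal U)\ge\eta\qquad\text{for some }n\in[r,\,Cr(r/\sigma)^b].
\]
In particular, $Q_n$ does not converge to $P$ in probability.
\end{theorem}

\noindent{\bf Proof.}
\emph{Choice of the constants.}
As $P$ is non-degenerate, we can fix $L$ and $\rho$ so that, for each type,
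\begin{equation}\label{U1}
P\big(\text{some loop of this type lies in }\{2/L<|z|<1/2\}\big)>\rho.
\end{equation}
Choose $\iota(P)<a<a'<1-1/b$ and an integer $J\ge2$ with $a(1+1/J)<a'$. Let $N$ and $c_*$ be given by Proposition~\ref{gluing} for $M=128^{2J}$. Put $W=128^j$ and $K=W^J$, where $j$ is such that
\begin{equation}\label{choice}
c_*\theta(KW)^{-a}\ge K^{-a'},\qquad K^{1-a'}\ge2K^{1/b},\qquad
\mu_P\Big(\frac1{8KW}\Big)>2(KW)^{-a}.
\end{equation}
The first two conditions hold for all large $j$. The third holds for infinitely many $j$, because $a>\iota(P)$, $\mu_P$ is non-decreasing, and $KW$ grows geometrically in $j$.

\medbreak
\emph{The neighborhood.}
Approximate in $L^1(P)$ the indicators of two events that give the last inequality in \eqref{choice}. We get continuous functions $X$ and $Y$ with values in $[0,1]$ such that
\begin{equation}\label{U2}
|P(XY)-P(X)P(Y)|>2(KW)^{-a}P(Y).
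\end{equation}
Here $X$ depends on the loops in $\{|z|<1/(8KW)\}$, and $Y$ on those that avoid $[-1,1]^2$. Let $\mathcal U$ be the set of laws that satisfy \eqref{U1} and \eqref{U2}. It is open, since the events in \eqref{U1} are open. We make two observations.

First, if $Q_{Lm}\in\mathcal U$, then $(0,m)$ is regular. Indeed, a loop of type $+$ as in \eqref{U1} gives a dual circuit in $\La_{Lm}$ that surrounds an open circuit around $\La_m$. Inside the outermost dual circuit of $\La_{Lm}$ around the origin, the law is free, and is thus dominated by $\phi^0_{\La_{Lm}}$. So this last measure gives probability greater than $\rho$ to an open circuit around $\La_m$. The type $-$ gives the other condition.

Second, if $t$ is a multiple of $KW$ and $Q_{8t}\in\mathcal U$, then
\begin{equation}\label{delta}
\delta\big(t/(KW),8t\big)>(KW)^{-a}.
\end{equation}
Indeed, $Y$ depends only on the edges outside $\La_{8t}$, and the conditional mean of $X$ given these edges is within $2\delta(t/(KW),8t)$ of its mean.

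\medbreak
\emph{Good environments.}
Let $t_0$ be the smallest power of two that is at least $KWNr$, and put $t_k=K^kt_0$ and $r_0=t_0/(KW)$. Let $\ell\ge1$, and suppose that
\begin{equation}\label{hyp}
\PP(Q_n\notin\mathcal U)<\eta\qquad\text{for all }n\in[r,8t_\ell].
\end{equation}
We will bound $\ell$. Put $t=t_\ell/8$, fix $x\in\ZZ^2$ with $|x|\le t/8$, and consider the following events.
\begin{itemize}
\item $\mathcal G_0$: $\delta(r_0,8t_0)>(KW)^{-a}$.
\item $\mathcal G_k$, for $1\le k\le\ell$: $G_{t_k}(t_{k-1}/W)>\theta(KW)^{-a}$, and the scales $t_{k-1}/128^i$, $1\le i\le j$, are $N$-regular.
\item $\mathcal G_{\ell+1}$: the scale $t$ is regular when the origin is moved to $-x$.
\end{itemize}
By the two observations, Lemma~\ref{frames}(iv), translation invariance and a union bound, each event fails with probability at most $C_1\eta$, where $C_1$ depends only on $N$ and $j$. We set $\eta=1/(8C_1)$.

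The event $\mathcal G_0$ depends on the parameters in $\La_{8t_0}$. For $1\le k\le\ell$, the event $\mathcal G_k$ depends on those in $\La_{8t_k}\setminus\La_{t_{k-1}/(4W)}$, and $\mathcal G_{\ell+1}$ depends on those outside $\La_{t_\ell/64}$. So each event is independent of the family of all those that are not its neighbors in the list.

The Lov\'asz local lemma \cite[Lemma 5.1.1]{AS}, with all weights equal to $1/2$, says that if each of $m$ events fails with probability at most $1/8$ and is independent of the family of all but two of the others, then all of them hold with probability at least $2^{-m}$. Hence
\begin{equation}\label{lll}
\PP(\mathcal G_0\cap\dots\cap\mathcal G_{\ell+1})\ge2^{-\ell-2}.
\end{equation}

\medbreak
\emph{Propagation of the influence.}
Fix an environment in this intersection. By \eqref{start} and \eqref{choice}, there is an increasing event in $\La_{r_0}$ whose indicator $f$ satisfies $F(t_0)\ge K^{-a'}$. We claim that
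\begin{equation}\label{induction}
F(t_k)\ge K^{-a'}F(t_{k-1})\qquad\text{for }0\le k\le\ell.
\end{equation}
This holds for $k=0$, as $F\le1$. Suppose that it holds up to $k-1$, and take $g=g_{t_k}$, $n=8t_k$ and $G=G_{t_k}$. The induction hypothesis and $\mathcal G_k$ give
\[
F(t_{k-1}/W)\le F(t_{k-2})\le KF(t_{k-1}),\qquad
G(t_{k-1})\le2\le KG(t_{k-1}/W).
\]
With $s_i=t_{k-1}/128^i$, it follows that
\[
\prod_{i=1}^j\frac{F(s_i)}{F(128s_i)}\cdot\frac{G(128s_i)}{G(s_i)}\le K^2=M^j.
\]
All these ratios are at least $1$, so there is an $i$ for which both are at most $M$. Proposition~\ref{gluing} applies at $s_i$. Since $|g|\le1$ and $g$ depends only on edges outside $\La_{t_k}$, we get
\[
F(t_k)\ge\cov(f,g)\ge c_*F(s_i)G(s_i)\ge c_*\theta(KW)^{-a}F(t_{k-1}).
\]
By \eqref{choice}, this proves \eqref{induction}. In particular $F(t_\ell)\ge K^{-a'(\ell+1)}$.

\medbreak
\emph{Summation.}
Apply Lemma~\ref{frames}(i) with center $-x$ and $n=8t$. As $-x+\La_{5t}\subset\La_{t_\ell}$, the covariance of $f$ with the translate of $g_t$ is at least $\theta F(t_\ell)$. The function $\sum_{e\in\La_{r_0}}\om_e-f$ is increasing, so the same bound holds with this sum in place of $f$. In all other environments, the covariance of the sum with the translate of $g_t$ is non-negative. Translating by $x$ and using \eqref{lll}, we get, under $\phi^0_{\La_{8t}}$,
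\[
\sum_{e\in x+\La_{r_0}}\EE\,\cov(\om_e,g_t)\ge\theta\,2^{-\ell-2}K^{-a'(\ell+1)}.
\]
We sum over the at least $(t/4)^2$ values of $x$. Each edge is counted at most $9r_0^2$ times, so Lemma~\ref{upper} gives
\[
(t/4)^2\,\theta\,2^{-\ell-2}K^{-a'(\ell+1)}\le36\,q\,r_0^2\,t/\sigma.
\]
Since $t=K^\ell t_0/8$ and $r_0\le t_0$, this and \eqref{choice} imply that
\[
K^{\ell/b}\le(K^{1-a'}/2)^\ell\le C_2t_0/\sigma,
\]
where $C_2\ge1$ depends only on $q$, $P$ and $b$. So \eqref{hyp} is false for the least $\ell$ with $K^\ell>(C_2t_0/\sigma)^b$. For this $\ell$, we have $8t_\ell\le Cr(r/\sigma)^b$.
\qed

\section{Relevance of disorder}

Let $D$ be a simply connected domain that contains $[-1,1]^2$, possibly the whole plane. Let $P_{\kappa,D}$ be the law of the loops around the origin in a nested $\CLE_\kappa$ in $D$, with alternating types. If $D\ne\CC$, the outermost loop has a prescribed type, which corresponds to free or wired conditions. If $D=\CC$, the choice between the two alternating assignments is made by an independent fair coin.

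For a loop $\gamma$ around the origin, let $U(\gamma)$ be the component of $\CC\setminus\gamma$ that contains the origin, and $\CR(\gamma)$ its conformal radius seen from there. When $D\neq\CC$, let $\gamma_1,\gamma_2,\dots$ be the successive loops, starting from the outermost one. We use three known facts, valid for $8/3<\kappa<8$.

\begin{enumerate}
\item The ensemble is conformally invariant. Given $\gamma_1,\dots,\gamma_k$, the subsequent loops are those of a nested $\CLE_\kappa$ in $U(\gamma_k)$ \cite{Sh,SW}. In the plane, the same holds inside the outermost loop whose conformal radius is below a given number \cite{KW,GMQ}.

\item (Schramm, Sheffield and Wilson \cite{SSW}.) The successive decrements of the logarithm of the conformal radius, starting from that of $D$, are independent copies of a positive variable $Z$ of finite mean. For $\lambda\le0$,
\[
E(e^{\lambda Z})=\frac{-\cos(4\pi/\kappa)}{\cos\big(\pi\sqrt{(1-4/\kappa)^2+8\lambda/\kappa}\,\big)}.
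\]
This decays subexponentially as $\lambda\to-\infty$, so $Z$ takes arbitrarily small values with positive probability.

\item (Liu, Wu and Zhuang \cite[Theorem 1.5 and Remark 1.6]{LWZ}.) Let $D\ne\CC$ be any simply connected domain containing the origin. The loop $\gamma_2$ does not touch $\partial D$. Let $m_D^{\rm odd}$ and $m_D^{\rm even}$ be the intensity measures of the loops $\gamma_k$ that do not touch $\partial D$, for odd and even $k$. Then $m_D^{\rm odd}$ has a density with respect to $m_D^{\rm even}$. It is a function of the number $\varrho$ such that the annulus between $\partial D$ and the outer boundary of the loop is conformally equivalent to the round annulus with radii $\varrho$ and $1$. As $\varrho\to0$, this density is
\[
1+4\cos\Big(\frac{\kappa-4}{4}\pi\Big)\varrho^{\,\iota}+O(\varrho^{\,2\iota}),\qquad\iota=\frac{3\kappa}8-1.
\]
\end{enumerate}

We will apply the last fact inside a random enclosing loop, as is also done in \cite{Pe} for the homogeneous model.

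\begin{prop}\label{cle}
For $8/3<\kappa<6$, the law $P=P_{\kappa,D}$ is non-degenerate and $\iota(P)\le3\kappa/8-1$.
\end{prop}

\noindent{\bf Proof.}
Fix $\beta>0$. Among the loops contained in $(-\eps,\eps)^2$ with conformal radius at least $\eps^{1+\beta}$, let $\gamma^\eps$ be the innermost one. Let $A_\eps$ be the event that $\gamma^\eps$ exists and has type $+$.

We first work in a fixed simply connected domain $U\ne\CC$ containing the origin. The images of the loops $\gamma_{2k+2}$ under the normalized uniformizing maps of $U(\gamma_{2k})$ are i.i.d.\ compact subsets of the disc. By Koebe's distortion theorem, there is $C$ such that the set of $k$ with $\gamma_{2k+2}\subset\{|z|\le C\,\CR(\gamma_{2k})\}$ almost surely has a positive asymptotic density. Also, $-k^{-1}\log\CR(\gamma_k)$ converges almost surely to $E(Z)$. Hence $\gamma^\eps$ almost surely exists for all small $\eps$. This also proves non-degeneracy.

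Let $p_{\rm odd}$ and $p_{\rm even}$ be the probabilities that $\gamma^\eps$ exists and has odd or even index. By the first two facts, they are the integrals, against $m_U^{\rm odd}$ and $m_U^{\rm even}$, of the same function
\[
1\{\gamma\subset(-\eps,\eps)^2,\ \CR(\gamma)\ge\eps^{1+\beta}\}\;
\mathrm{Prob}\big(e^{-Z}\CR(\gamma)<\eps^{1+\beta}\big).
\]
On its support, $c\eps^{1+\beta}\le\varrho\le C\eps$, by Koebe's theorem and monotonicity of the modulus, with constants depending on $U$. The cosine in the third fact is positive, and $p_{\rm odd}+p_{\rm even}\to1$. It follows that $p_{\rm odd}-p_{\rm even}\ge c'\eps^{(1+\beta)\iota}$ for small $\eps$. Writing $P_U^+$ and $P_U^-$ for the two typed ensembles in $U$, this means that
\begin{equation}\label{gap}
|P_U^+(A_\eps)-P_U^-(A_\eps)|\ge c'\eps^{(1+\beta)\iota}.
\end{equation}

Suppose now that $D\ne\CC$. On the event that $\gamma_k$ avoids $[-1,1]^2$, so do all the previous loops. On this event, the conditional probability of $A_\eps$ given $\gamma_1,\dots,\gamma_k$ is therefore almost surely within $\mu_P(\eps)$ of $P(A_\eps)$, for all rational $\eps<1$. By the first fact, this conditional probability is $P^+_{U(\gamma_k)}(A_\eps)$ or $P^-_{U(\gamma_k)}(A_\eps)$, according to the parity of $k$.

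With positive probability, $\CR(\gamma_3)$ is so close to the conformal radius of $D$ that $U(\gamma_3)$ contains $[-1,1]^2$. So $m_D^{\rm odd}$ charges the loops that avoid this square. Since $m_D^{\rm odd}$ is absolutely continuous with respect to $m_D^{\rm even}$, we can pick one such loop $\gamma$ outside the exceptional sets of both parities. For $U=U(\gamma)$, the left-hand side of \eqref{gap} is then at most $2\mu_P(\eps)$ for all rational $\eps<1$. Hence $\iota(P)\le(1+\beta)\iota$, and $\beta$ was arbitrary.

If $D=\CC$, we first condition on the outermost loop with conformal radius below a large number, and on the loops outside it, with their types. With positive probability, they all avoid $[-1,1]^2$. For almost every such realization, the last two paragraphs apply to the successive loops inside this one.
\qed

\medbreak
Since $3\kappa/8-1<1$ exactly when $\kappa<16/3$, and $\kappa(q)\in[4,16/3)$ for $2<q\le4$, Theorem~\ref{general} and Proposition~\ref{cle} give our main result.

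\begin{theorem}\label{main}
Let $2<q\le4$ and $\kappa=\kappa(q)$, or more generally let $q>1$ and $8/3<\kappa<16/3$. If the parameters $p_e\in[0,1]$ are i.i.d.\ and not constant, then the quenched law $Q_n$ does not converge in probability to $P_{\kappa,D}$.

More precisely, for $b>8/(16-3\kappa)$, there are a neighborhood $\mathcal U$ of $P_{\kappa,D}$ and constants $\eta>0$ and $C$, none of which depends on the law of the parameters, such that for every $r\ge1$,
\[
\PP(Q_n\notin\mathcal U)\ge\eta\qquad\text{for some }n\in[r,\,Cr(r/\sigma)^b].
\]
\end{theorem}

The assumption $[-1,1]^2\subset D$ is only a normalization, since any domain containing the origin satisfies it after a dilation by an integer.

\section{Informal discussion}

The exponent $8/(16-3\kappa)=1/(1-\iota)$ is the one given by the heuristic of the introduction, in which $\sigma n^{1-\iota}$ becomes of order one. It equals $5$ for $q=3$ and $2$ for $q=4$. A weakly disordered three-state model is thus expected to resemble the homogeneous one over a very long range of scales. Theorem~\ref{main} shows that, starting from a fixed scale, this range ends before $\sigma^{-b}$, up to a constant, for any $b>5$. At $q=2$ we have $\iota=1$, and our two bounds on the influence are compatible, in agreement with \cite{O2}.

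Let us also say what we do not prove. We do not construct the scaling limit of the disordered model. One expects $Q_n$ to remain random at criticality, and Theorem~\ref{general} only says that a non-degenerate deterministic limit would have mixing exponent at least $1$. The proof uses a long run of consecutive scales, so it does not exclude convergence to $\CLE_\kappa$ along a sparse subsequence. Finally, our statements concern the quenched law of the nested loops. The averaged law, and the law of a single Dobrushin interface, would need further arguments.

\end{document}
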